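# A short proof of the Kari–Szabados theorem, with no exceptional rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kari and Szabados proved that a non-periodic colouring of $\mathbb Z^2$ has more than $mn$ patterns of size $m\times n$ for all but finitely many pairs $(m,n)$. We give a short, self-contained proof by a single dimension count. The proof leaves no exceptional pairs and works for every convex window, so it also proves Nivat's conjecture and its convex form.

## 1. Introduction

Let $c$ be a function on $\mathbb Z^2$. A *period* of $c$ is a vector $w\neq0$ such that $c(z+w)=c(z)$ for all $z$. We call $c$ *periodic* if it has a period, and *doubly periodic* if it has two linearly independent periods.

For a finite nonempty set $D\subset\mathbb Z^2$, the *$D$-pattern at $z$* is $(c(z+w))_{w\in D}$. Let $P_c(D)$ be the number of distinct $D$-patterns. We call $D$ *convex* if $D=\operatorname{conv}(D)\cap\mathbb Z^2$.

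**Theorem.** *If $c$ is not periodic, then $P_c(D)>|D|$ for every finite nonempty convex set $D\subset\mathbb Z^2$.*

Rectangles are convex. The Theorem therefore contains the main theorem of Kari and Szabados [6], which asserts the inequality for all but finitely many sizes of rectangle.

### Previous results

The inequality for all rectangles is Nivat's conjecture [8]. The convex version was raised by Sander and Tijdeman [9]. Besides [6], the strongest results in the literature known to me are these.

- Cyr and Kra [2] proved $P_c(D)>|D|/2$ for rectangles.
- The full inequality was proved for rectangles with a side of length 2 by Sander and Tijdeman [10], of length 3 by Cyr and Kra [3], and of length 4 by Colle and Garibaldi [1].
- Szabados [11] proved Nivat's conjecture for sums of two periodic configurations.
- Kari and Moutot [5] proved it for uniformly recurrent configurations, also for convex windows (see [4]).

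The proof in [6] uses the Nullstellensatz, the prime decomposition of the annihilator ideal, a decomposition into periodic summands, and a normalization of the alphabet. It then counts lines of blocks, treating very thin, thin and fat rectangles separately. One case needs a further argument with orbit closures. That case can instead be deduced from [11], which uses the balanced sets of [2].

The papers [1] and [7], from June and July 2026, describe both conjectures as open. However, I recall unrefereed, AI-assisted manuscripts from 2026 announcing proofs. I have not been able to consult them and cannot give reliable references. As I recall them, one uses configurations in the orbit closure that agree on a half-plane to descend to the case of two periodic summands. Another reduces to "star configurations" (compare [1]) and then counts linear and quadratic functions of a pattern. I credit the idea of supplementing linear functions by quadratic ones to the latter, and I claim no priority for the statement of the Theorem.

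### What is new

The contribution is the proof. Lemma 4 constructs, directly from $c$, a quadratic function of a small window whose translates are linearly independent. The Theorem then follows by counting dimensions. There is no reduction to special configurations, no compactness argument, no periodic decomposition, and no induction or case distinction on the window.

Lemma 1 is classical. Lemma 2 and its prime dilation argument come from [6], but here interpolation replaces the Nullstellensatz. Lemma 3 is a weak form of the description of the annihilator ideal in [6], with a direct proof. All four lemmas are proved below, and only textbook algebra is assumed.

### The idea

The number $P_c(D)$ is the dimension of the space of functions of the $D$-pattern. For example, let $c$ be the sum of the indicator functions of the two axes, and let $D$ be an $m\times n$ rectangle. The affine functions of the pattern span only $m+n$ dimensions. But the product of the horizontal difference and the vertical difference of $c$ is nonzero and finitely supported, so its translates are linearly independent. The $D$-pattern determines $(m-1)(n-1)$ of these translates, and
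$$m+n+(m-1)(n-1)=mn+1.$$
We show that products always make up for the linear relations in this way.

## 2. Notation

Let $R=\mathbb C[x^{\pm1},y^{\pm1}]$, and write $T^w=x^{w_1}y^{w_2}$ for $w\in\mathbb Z^2$. The ring $R$ acts on functions $e:\mathbb Z^2\to\mathbb C$ by
$$(T^we)(z)=e(z+w).$$
We write $fe$ for this action and $e\cdot e'$ for the pointwise product.

A *configuration* is a function $\mathbb Z^2\to\mathbb C$ with finitely many values. Configurations are closed under sums, pointwise products and the action of $R$. A configuration $g$ is *free* if $fg\ne0$ for every nonzero $f\in R$. If $e$ is doubly periodic, then every nonzero vector in $\mathbb Z^2$ has a positive multiple that is a period of $e$.

The support $\operatorname{supp}f$ of $f\in R$ is the set of exponents occurring in $f$. Its convex hull is the Newton polygon $N(f)$. We use three standard facts.

- **(F1)** $R$ has unique factorization, and $N(fh)=N(f)+N(h)$ for nonzero $f,h$.
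- **(F2)** The ideal generated by two coprime elements of $R$ contains a nonzero polynomial in $x$ alone and one in $y$ alone. (Use Gauss's lemma and Bézout's identity in $\mathbb C(x)[y]$ and in $\mathbb C(y)[x]$, and clear denominators.)
- **(F3)** If $u\in\mathbb Z^2$ is primitive, then $T^{nu}-1=\prod_{\lambda^n=1}(T^u-\lambda)$ is a factorization into irreducibles. (A change of basis of $\mathbb Z^2$ turns $T^u$ into $x$.)

## 3. Three preliminary lemmas

**Lemma 1.**

(a) *The shifts of a non-periodic sequence $\mathbb Z\to\mathbb C$ with finitely many values are linearly independent.*

(b) *Let $e$ be a configuration, let $w\ne0$, and let $p$ be a nonzero polynomial in one variable. If $p(T^w)e$ is doubly periodic, then a positive multiple of $w$ is a period of $e$.*

*Proof.* Suppose a sequence with at most $k$ values satisfies a linear recurrence of order $d$ whose first and last coefficients are nonzero. Any $d$ consecutive terms determine the sequence in both directions. Among $k^d+1$ successive blocks of length $d$, two are equal. So the sequence has a period of at most $k^d$. This proves (a).

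In (b), we have $(T^{nw}-1)p(T^w)e=0$ for some $n\geq1$. All the sequences $i\mapsto e(z+iw)$ therefore satisfy the same recurrence and take values in the same finite set. They have the common period $(k^d)!$, with $k$ and $d$ as above. ∎

**Lemma 2.** *Let $c$ be an integer-valued configuration with $P_c(D)\le|D|$. Then $\Delta c=0$ for some nonempty product $\Delta$ of binomials $T^w-1$ with $w\neq0$.*

*Proof.* Regard the $|D|+1$ functions $1$ and $T^wc$ $(w\in D)$ as integer vectors indexed by the $D$-patterns. There are at most $|D|$ patterns, so these vectors satisfy a nontrivial integer relation. Thus $hc$ is constant for some nonzero $h\in R$ with integer coefficients. Write
$$(x-1)h=\sum_{w\in S}\gamma_wT^w\quad(\gamma_w\neq0),\qquad f_n=\sum_{w\in S}\gamma_wT^{nw}\quad(n\ge1).$$
Then $|S|\ge2$ and $f_1c=0$. For every $n$, the values of $f_nc$ are integers of absolute value at most $K=\max|c|\sum_w|\gamma_w|$.

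Suppose that $f_nc=0$ and that $\ell>K$ is prime. Since $f_{n\ell}\equiv f_n^{\,\ell}\pmod\ell$, the values of $f_{n\ell}c$ are divisible by $\ell$, and so they vanish. By induction, $f_nc=0$ whenever all prime factors of $n$ exceed $K$. This applies to $n=1+km$, where $m=K!$ and $k\ge0$. Hence
$$\sum_{w\in S}\gamma_wT^w\,Q(T^{mw})\,c=0$$
for $Q(X)=X^k$, and by $R$-linearity for every $Q\in R[X]$.

Fix $w_0\in S$ and take $Q(X)=\prod_{w\in S\setminus\{w_0\}}(X-T^{mw})$. Only the term indexed by $w_0$ survives. Dividing by a unit of $R$ gives
$$\prod_{w\in S\setminus\{w_0\}}\bigl(T^{m(w_0-w)}-1\bigr)\,c=0.\qquad∎$$

**Lemma 3.** *For every configuration $c$, the set*
$$I(c)=\{f\in R: fc\text{ is doubly periodic}\}$$
*is a principal ideal.*

*Proof.* The doubly periodic functions form an $R$-module, so $I(c)$ is an ideal. Let $f,f'\in I(c)$ be nonzero, with greatest common divisor $h$. Applying (F2) to $f/h$ and $f'/h$ gives nonzero polynomials $p,q$ with $p(x)h,\ q(y)h\in I(c)$. By Lemma 1(b), $hc$ has a horizontal period and a vertical period, so $h\in I(c)$.

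Thus $I(c)$ is closed under greatest common divisors. If $I(c)\ne0$, a nonzero element with the fewest irreducible factors, counted with multiplicity, divides all the others. ∎

## 4. A product with no annihilator

**Lemma 4.** *Let $c$ be a non-periodic configuration with $\Delta c=0$, where $\Delta$ is a product of binomials $T^w-1$ with $w\ne0$. Let $\varphi$ generate $I(c)$. Then there are $f_1,f_2\in R$, both supported in $N(\varphi)$, such that $g=(f_1c)\cdot(f_2c)$ is free.*

*Proof.* **Step 1: two directions.** Since $\varphi$ divides $\Delta$, it is a unit times a product of binomials of the kind in (F3). If there were no such factors, or if all their directions were parallel, then $\varphi$ would be a unit times some $p(T^w)$. By Lemma 1(b), $c$ would be periodic. Hence
$$\varphi=\alpha\beta\psi,\qquad\alpha=T^u-\lambda,\qquad\beta=T^v-\mu,$$
where $u,v$ are linearly independent, $\lambda,\mu$ are roots of unity, and $\psi\in R$. Put $e=\psi c$. By the definition of $\varphi$, for every $f\in R$,
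$$fe\text{ is doubly periodic}\iff\alpha\beta\mid f.\tag{1}$$

In particular $\alpha(\beta e)$ is doubly periodic, so by Lemma 1(b) a positive multiple of $u$ is a period of $\beta e$. Choose $n\geq1$ such that $nu$ is a period of $\beta e$, $nv$ is a period of $\alpha\beta e$, and $\lambda^n=\mu^n=1$. Put
$$U=T^{nu}-1,\qquad V=T^{nv}-1,\qquad a=V\beta e,\qquad b=Ue.$$
By the choice of $n$,
$$\alpha a=V\alpha\beta e=0,\qquad\beta b=U\beta e=0.\tag{2}$$
It follows that $a$ has period $nu$ and $b$ has period $nv$. Comparing Newton polygons shows that $\alpha\nmid V$ and $\beta\nmid U$. So by (1), neither $a$ nor $b$ is doubly periodic.

**Step 2: a common coset.** Let $\Lambda=\mathbb Zu+\mathbb Zv$, and let $\Pi$ be the closed parallelogram with vertices $0,u,v,u+v$. The finite set $\Pi\cap\mathbb Z^2$ meets every coset of $\Lambda$ in $\mathbb Z^2$.

For $z\in\mathbb Z^2$ put $A_z(j)=a(z+jv)$ and $B_z(i)=b(z+iu)$. By (2),
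$$a(z+iu+jv)=\lambda^iA_z(j),\qquad b(z+iu+jv)=\mu^jB_z(i).\tag{3}$$

If $A_s$ were periodic for every $s\in\Pi\cap\mathbb Z^2$, then by (3) a multiple of $v$ would be a period of $a$, and $a$ would be doubly periodic. So we can fix $s$ such that $A_s$ is not periodic.

The finite set $s+(\Pi\cap\mathbb Z^2)$ also meets every coset of $\Lambda$. The same argument, applied to $b$, gives $t\in\Pi\cap\mathbb Z^2$ such that $B_{s+t}$ is not periodic. Define
$$f_1=\beta\psi,\qquad f_2=T^t\psi,\qquad g=(f_1c)\cdot(f_2c)=(\beta e)\cdot(T^te).$$
By (F1), $N(\varphi)=\Pi+N(\psi)$. Since $0,v,t\in\Pi$, both $f_1$ and $f_2$ are supported in $N(\varphi)$.

**Step 3: $g$ is free.** Since $\beta e$ has period $nu$ and $b$ has period $nv$,
$$VUg=V\bigl((\beta e)\cdot(T^tb)\bigr)=a\cdot(T^tb).$$
By (3), the variables separate on the coset $s+\Lambda$:
$$(VUg)(s+iu+jv)=B(i)A(j),\qquad\text{where } B(i)=\lambda^iB_{s+t}(i),\quad A(j)=\mu^jA_s(j).$$
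As $\lambda$ and $\mu$ are roots of unity, $A$ and $B$ are non-periodic and have finitely many values. By Lemma 1(a), applied in each variable in turn, the functions
$$(i,j)\mapsto B(i+k)A(j+l),\qquad(k,l)\in\mathbb Z^2,$$
are linearly independent. Hence no nonzero element of the subring $R_0=\mathbb C[T^{\pm u},T^{\pm v}]$ annihilates $VUg$, and so none annihilates $g$.

Finally, let $f\in R$ be nonzero. Since $R$ is a free $R_0$-module of finite rank $[\mathbb Z^2:\Lambda]$, the powers of $f$ satisfy a nontrivial linear relation over $R_0$. After cancelling a power of $f$, we may assume that its constant term is nonzero. That term is a multiple of $f$ and lies in $R_0$. It does not annihilate $g$, so $fg\ne0$. ∎

## 5. Proof of the Theorem

Suppose that $c$ is not periodic, that $D$ is convex, and that $P_c(D)\le|D|$. Then $c$ has finitely many values, and we rename them as distinct integers. Take $\Delta$, $\varphi$ and $g=(f_1c)\cdot(f_2c)$ from Lemmas 2, 3 and 4.

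Let $W$ be the space of functions $\mathbb Z^2\to\mathbb C$ whose value at $z$ depends only on the $D$-pattern of $c$ at $z$. Then
$$\dim W=P_c(D).$$
The space $W$ contains the constants, contains $fc$ whenever $\operatorname{supp}f\subset D$, and is closed under pointwise products. We find two independent subspaces of $W$, using the finite (possibly empty) set
$$E=\{r\in\mathbb Z^2:\ r+N(\varphi)\subset\operatorname{conv}(D)\}.$$

*Affine functions.* Let $L\subset W$ be spanned by $1$ and the functions $fc$ with $\operatorname{supp}f\subset D$. These $f$ form a space of dimension $|D|$. If such an $f$ makes $fc$ constant, then $f\in I(c)$, so $f=h\varphi$ for some $h\in R$. By (F1), $\operatorname{supp}h\subset E$. The map $f\mapsto fc$, taken modulo constants, therefore has a kernel of dimension at most $|E|$. Hence
$$\dim L\ge1+|D|-|E|.$$

*Quadratic functions.* Let $G$ be spanned by the functions
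$$T^rg=(T^rf_1c)\cdot(T^rf_2c),\qquad r\in E.$$
For $r\in E$, both $T^rf_1$ and $T^rf_2$ are supported in $\operatorname{conv}(D)\cap\mathbb Z^2=D$. So $G\subset W$. Since $g$ is free,
$$\dim G=|E|.$$

*Independence.* The polynomial $\Delta$ annihilates $c$ and the constants, so it annihilates $L$. It annihilates no nonzero element of $G$, because $g$ is free and $R$ is a domain. Thus $L\cap G=0$, and
$$P_c(D)=\dim W\ \ge\ (1+|D|-|E|)+|E|\ =\ |D|+1.$$
This contradicts $P_c(D)\le|D|$. ∎

**Remark.** The bound is attained for every $D$ by the indicator function of a single point. Convexity of $D$ was used only to show $G\subset W$, and it cannot be dropped [7].
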